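\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem*{thmone}{\textsc{Theorem 1}}
\newtheorem*{thmtwo}{\textsc{Theorem 2}}
\newtheorem*{prop}{\textsc{Proposition}}
\newtheorem*{lem}{\textsc{Lemma}}
\newtheorem*{cor}{\textsc{Corollary}}
\theoremstyle{remark}
\newtheorem*{rem}{\textsc{Remark}}

\newcommand{\wt}{\widetilde}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\tpi}{\tilde{\pi}}

\title[Local integrability of twisted characters]
{Local integrability of twisted characters\\ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 22E35}
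\keywords{twisted character, local integrability, orbital integral, positive characteristic, Bruhat--Tits building}

\begin{document}

\begin{abstract}
We prove that the characters, ordinary or twisted, of a reductive group over a non-archimedean local field are locally integrable functions, whatever the characteristic of the field. We also prove Harish-Chandra's bound for regular orbital integrals in this generality, uniformly in the centralizer. For connected groups, the density of regular orbital integrals and the elliptic orthogonality relations follow in every characteristic. The proof truncates a character on the building, as Meyer and Solleveld do, and estimates the error on average.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent{\bf 1.1.} --- Endoscopy begins with identities between orbital integrals and is meant to end with identities between characters. The bridge is Harish-Chandra's regularity theorem: the character of a representation of finite length, which is defined only as a distribution, is a locally integrable function. Over $p$-adic fields this is due to Harish-Chandra \cite{HC1,HC3}, and to Clozel \cite{Cl} for twisted characters. It is the reason why a relation between characters can be tested on regular elements, why regular orbital integrals control all invariant distributions, and why elliptic characters satisfy orthogonality relations. These facts underlie the spectral argument by which Lemaire, M\oe glin and Waldspurger \cite{LMW} extend the twisted fundamental lemma from the unit element to the whole spherical Hecke algebra.

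\medskip
\noindent{\bf 1.2.} --- The article \cite{LMW} is set in characteristic zero, and names local fields of characteristic $p$ as a further goal. The geometric side of the theory has since advanced a great deal: see \cite{LW} for small residual characteristic, \cite{BI} for the standard fundamental lemma in characteristic $p$, and \cite{HD} for the weighted fundamental lemma. The regularity theorem has not followed.

In characteristic $p$ a character is known to be locally constant on the regular set \cite{HC2,Le2}, but its integrability has been obtained only in special cases. The group $GL(n)$ is treated by Rodier \cite{Ro} for $p>n$, and by Lemaire \cite{Le1} for general $p$. Cluckers, Gordon and Halupczok \cite{CGH} use motivic integration to deduce the case of large $p$ from characteristic zero. Tsai \cite{Ts} derives integrability from the local character expansion, when one is available. Aizenbud, Gourevitch, Kazhdan and Sayag \cite{AGKS} have recently returned to the cuspidal representations of $GL(n)$; for small $p$ their result depends on resolution of singularities. As far as we know, no earlier result covers a general group in small characteristic.

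The classical method cannot work there. It bounds a character by $|D|^{-1/2}$, where $D$ is the Weyl discriminant, and uses the local integrability of that function. For $GL(2)$ in characteristic $2$ one has $|D(g)|^{-1/2}=|\det g|^{1/2}|\tr\, g|^{-1}$, which is not locally integrable. There are also infinitely many classes of maximal tori, and there is no exponential map and no rational Jordan decomposition.

\medskip
\noindent{\bf 1.3.} --- Here we remove all restrictions. Let $F$ be any non-archimedean local field, $G$ a connected reductive group over $F$, $\wt G$ a twisted space under $G$, and $\omega$ a character of $G(F)$. We prove the following.
\begin{itemize}
\item The character of every representation of finite length of $(\wt G(F),\omega)$ is a locally integrable function. It is even locally $L^{1+\delta}$ for some $\delta>0$ (Theorem 1 of \ref{characters}).
\item Regular orbital integrals are bounded by a constant times $|D|^{-1/2}$, uniformly over all tori (Theorem 2 of \ref{orbital}).
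\item Characters are bounded by a constant times $|D|^{-1/2}$ on the elliptic set, and by the same function times a power of a logarithm elsewhere (Theorem 1 again).
\end{itemize}
In Section 6 we deduce, for connected groups in every characteristic, the density of regular orbital integrals, the elliptic orthogonality relations, and a bound for the multiplicities of $K$-types.

\medskip
\noindent{\bf 1.4.} --- Two things known in characteristic zero are not proved here. We do not remove the logarithm on the non-elliptic set, as \cite{HC3} does, and we say nothing about the convergence of singular orbital integrals.

\medskip
\noindent{\bf 1.5.} --- Let us describe the proof of Theorem 1. Casselman's argument \cite{Ca} reduces it to a neighbourhood of an element that fixes a point $o$ of the building. There we use the truncated characters $\chi_R$ of Meyer and Solleveld \cite{MS1}, which are attached to convex subcomplexes of radius about $R$ around $o$. The value $\chi_R(\gamma)$ is bounded by a constant times the number of facets of the subcomplex fixed by $\gamma$. An effective form of Harish-Chandra's submersion principle \cite{HC2}, combined with Bernstein's argument for uniform admissibility, shows that $\chi_R(\gamma)$ no longer depends on $R$ once $R$ exceeds a linear function of $-\log|D(\gamma)|$.

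Up to this point we are close to \cite{MS2}, where truncated characters are used to study local constancy and growth. For cuspidal representations, the bound by a truncated orbital integral goes back to \cite{HC1}, and it is also the starting point of \cite{AGKS}.

\medskip
\noindent{\bf 1.6.} --- The new step is to estimate the number of fixed facets on average, without looking at tori at all. By Burnside's lemma, the mean number of facets within distance $R$ of $o$ that are fixed by an element of a compact open subgroup $K$ is at most the number of $K$-orbits of such facets. This is polynomial in $R$.

Now the stabilizer in $K$ of any facet contains an open subgroup, of fixed size, of a minimal parabolic subgroup. Moreover $D$ vanishes identically on no coset of a Borel subgroup. Hence, in each coset of each stabilizer, the elements with $|D|\leq\varepsilon$ make up a proportion $O(\varepsilon^\kappa)$, with $\kappa>0$ independent of the facet. Since $\chi_{R+1}-\chi_R$ is supported where $|D|$ is exponentially small in $R$, its $L^1$-norm is exponentially small, and the theorem follows.

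\medskip
\noindent{\bf 1.7.} --- Theorem 2 has a separate proof. Over an extension $E/F$ of bounded degree, Grothendieck's simultaneous resolution covers a bounded part of a regular orbit by finitely many bounded coordinate charts. These coordinates are not defined over $F$. We show that this does not matter: expanding them in a basis of $E$ produces boundedly many $F$-rational coordinate systems, one of which has a large enough Jacobian at any given point.

\section{Statement of the theorems}

\subsection{The objects; hypotheses and conventions}\label{objects}
Let $F$ be a non-archimedean local field of any characteristic, with ring of integers $\oo$, uniformizer $\varpi$ and residue field of order $q$. The normalized absolute value of $F$ is extended to an algebraic closure $\overline F$. Varieties are identified with their $\overline F$-points, and Lie algebras are denoted by gothic letters.

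Let $G$ be a connected reductive group over $F$, and let $\wt G$ be a twisted space under $G$, defined over $F$, with $\wt G(F)\neq\emptyset$. Thus $\wt G$ carries commuting simply transitive actions of $G$ on the left and on the right, and $\gamma\in\wt G$ defines an automorphism $\Int_\gamma$ of $G$ by $\gamma g=\Int_\gamma(g)\gamma$. Its differential is $\Ad_\gamma$. Let $\omega:G(F)\to\mathbb C^\times$ be a continuous character. We make no other hypothesis. The ordinary case is $\wt G=G$, $\omega=1$.

We fix an invariant form $\eta_G$ of top degree on $G$, defined over $F$. It gives a Haar measure $dg$ on $G(F)$ and a bi-invariant measure $d\gamma$ on $\wt G(F)$. For a compact subgroup $H$ of $G(F)$, we write $e_H$ for its Haar measure of total mass $1$. We let $G(F)^1$ be the intersection of the kernels of the $|\chi|$, for $\chi$ an $F$-rational character of $G$. It is generated by compact subgroups, so $|\omega|=1$ on it.

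A \emph{representation of $(\wt G(F),\omega)$} is a smooth complex representation $(\pi,V)$ of $G(F)$ together with a map $\tpi:\wt G(F)\to\mathrm{Aut}(V)$ such that
$$
\tpi(g\gamma g')=\omega(g')\,\pi(g)\tpi(\gamma)\pi(g').
$$
We always assume that $\pi$ has finite length. The character of $\tpi$ is the distribution $\Theta_{\tpi}(f)=\tr\,\tpi(f)$, for $f\in C_c^\infty(\wt G(F))$.

The letters $c$ and $C$ denote positive constants which may change from one occurrence to the next. Both may depend on $\wt G$, on $\omega$ and on the compact sets that have been fixed. Only $C$ may depend on $\tpi$.

\subsection{Regular elements}\label{regular}
Fix a finite separable extension $F'/F$ that splits $G$, and a Borel pair $(B,T)$ over $F'$ with $T$ split. Let $U$ be the unipotent radical of $B$, and $\overline U$ that of the opposite Borel subgroup. Let $\wt B$ and $\wt T$ be the normalizers of $B$ and of $(B,T)$ in $\wt G$. Then $\wt B=\wt TU$, and all elements of $\wt T$ induce the same automorphism $\theta$ of $T$.

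Every element of $\wt G$ is conjugate to an element of $\wt B$ \cite[7.2]{St}. So the characteristic polynomial of $\Ad_\gamma$ on $\g$ is divisible by that of $\theta$ on $\mathfrak t$. Let $D(\gamma)$ be the value of the quotient at $1$. This is a regular function on $\wt G$, defined over $F$ and invariant under conjugation. For $s\in\wt T$ and $u\in U$ we have
$$
D(su)=\det(1-\Ad_s;\mathfrak u)\,\det(1-\Ad_s^{-1};\mathfrak u).\leqno{(1)}
$$
When $s$ is replaced by $ts$ with $t\in T$, the factor of $\det(1-\Ad_s;\mathfrak u)$ attached to a $\theta$-orbit of positive roots has the form $1-z\prod_\beta\beta(t)$, where $z\neq0$ and $\beta$ runs over the orbit. Hence $D$ is not identically zero on $\wt T$. We call $\gamma$ \emph{regular} if $D(\gamma)\neq0$. In the ordinary case this means regular semisimple.

\begin{lem}
\leavevmode
\begin{enumerate}
\item[(i)] Let $s\in\wt T$ be regular, and define $v\in U$ by $u^{-1}su=sv$. Then $u\mapsto v$ is an automorphism of the variety $U$, with constant Jacobian $\det(1-\Ad_s^{-1};\mathfrak u)$.
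\item[(ii)] If $\gamma$ is regular, then $(1-\Ad_\gamma)\g+\mathfrak b'=\g$ for every Borel subgroup $B'$.
\item[(iii)] For every $\gamma\in\wt G$ and every Borel subgroup $B'$, the function $D$ is not identically zero on $\gamma B'$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $v=\Int_s^{-1}(u)^{-1}u$. Use root coordinates on $U$, ordered by height. The coordinates of $v$ of a given height are obtained by applying $1-\Ad_s^{-1}$ to those of $u$, and adding polynomials in coordinates of smaller height. This proves (i).

By (i), in proving (ii) we may assume $\gamma\in\wt T$. Let $\xi$ be a linear form on $\g$ that vanishes on $(1-\Ad_\gamma)\g$ and on $\mathfrak b'$. By the first condition $\xi$ vanishes on all root spaces, so it is fixed by $T$. The orbit $B\xi=U\xi$ is closed, being the orbit of a unipotent group on an affine variety. Since $G/B$ is complete, $G\xi$ is closed. By the second condition a cocharacter of $B'$ contracts $\xi$ to $0$. Hence $\xi=0$.

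For (iii) we may assume $B'=B$. If $D$ vanishes on $\gamma B$, then by invariance it vanishes on $B\gamma B$, and so on the closure of this set. That closure contains the closed Bruhat cell $\wt B$, on which $D$ is not identically zero.
\end{proof}

Let $\gamma\in\wt G(F)$ be regular. By (1), the Borel subgroups stable under $\gamma$ form a non-empty finite \'etale $F$-scheme, and its degree is bounded independently of $\gamma$. By part (i) of the lemma, there are therefore a separable extension $E\supset F'$ of bounded degree and $h\in G(E)$ such that $h^{-1}\gamma h\in\wt T(E)$. Let $S_0$ be the maximal torus of $T^\theta$. The reduced neutral component of the centralizer of $\gamma$ stabilizes each of these Borel subgroups, so by (i) it is the torus
$$
S_\gamma=hS_0h^{-1}.
$$
It is defined over $E$ and stable under the Galois group, hence defined over $F$.

For an $F$-torus $S$, put $\eta_S=\bigwedge dx_i/x_i$, where $(x_i)$ is a basis of the group of characters of $S$ over $\overline F$. We give $S(F)$ the Haar measure $|\eta_S|$, and we write $S(F)_0$ for its maximal compact subgroup. For regular $\gamma\in\wt G(F)$ put
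$$
n(\gamma)=\max(0,-\log_q|D(\gamma)|),\qquad \nu(\gamma)=\vol\,S_\gamma(F)_0,
$$
and let $r(\gamma)$ be the rank of the lattice $(S_\gamma(F)\cap G(F)^1)/S_\gamma(F)_0$. In the ordinary case, $r(\gamma)=0$ exactly when $\gamma$ is elliptic.

\begin{rem}
The function $\nu$ is bounded. Indeed, let $\eta$ generate the invariant forms of top degree on the N\'eron model of finite type of $S$. Over a splitting field the characters of $S$ extend to this model, so $|\eta_S|\leq|\eta|$. The $|\eta|$-volume of $S(F)_0$ is $q^{-\dim S}$ times the number of points of the special fibre, and this is bounded in terms of $\dim S$.
\end{rem}

\subsection{Characters}\label{characters}

\begin{thmone}
Let $\tpi$ be a representation of $(\wt G(F),\omega)$ of finite length. There is a locally constant function $\theta_{\tpi}$ on the set of regular elements of $\wt G(F)$ with the following properties.
\begin{enumerate}
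\item[(i)] It is locally integrable on $\wt G(F)$, and
$$
\Theta_{\tpi}(f)=\int_{\wt G(F)}f(\gamma)\theta_{\tpi}(\gamma)\,d\gamma,\qquad f\in C_c^\infty(\wt G(F)).
$$
\item[(ii)] For every compact $\Omega\subset\wt G(F)$ there is $\delta>0$, independent of $\tpi$, such that $\theta_{\tpi}\in L^{1+\delta}(\Omega)$.
\item[(iii)] For every compact $\Omega\subset\wt G(F)$ there is $C$ such that, for all regular $\gamma\in\Omega$,
$$
|\theta_{\tpi}(\gamma)|\leq C\,\nu(\gamma)\,|D(\gamma)|^{-1/2}\,(1+n(\gamma))^{r(\gamma)}.
$$
\end{enumerate}
\end{thmone}

The statement is local on $\wt G(F)$. We say that it holds \emph{at $\gamma_0$} if it holds on a compact open neighbourhood of $\gamma_0$ that does not depend on $\tpi$. The elements that are not regular form a set of measure zero, since they are the zeros of $D$.

\subsection{Orbital integrals}\label{orbital}
For regular $\gamma\in\wt G(F)$, we give $S_\gamma(F)\backslash G(F)$ the quotient measure, that is $|\eta_G/\eta_{S_\gamma}|$.

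\begin{thmtwo}
For every compact $\Omega'\subset\wt G(F)$ there is $c$ such that, for all regular $\gamma\in\wt G(F)$,
$$
\vol\{g\in S_\gamma(F)\backslash G(F): g^{-1}\gamma g\in\Omega'\}\leq c\,|D(\gamma)|^{-1/2}.
$$
\end{thmtwo}

\begin{rem}
For $GL(n)$, Weyl's integration formula turns this into the following statement: the image of a smooth measure of compact support under the characteristic polynomial map has bounded density. Estimates for this density are what requires resolution of singularities in \cite{AGKS}.
\end{rem}

\section{Two estimates for orbital integrals}

\subsection{Norms and congruence subgroups}\label{norms}
Let $A$ be a maximal split torus of $G$, and $P_0\supset A$ a minimal parabolic subgroup over $F$. Simple roots are those of $A$ relative to $P_0$. Let $\Lambda$ be the lattice of the elements $\lambda(\varpi)$, for $\lambda$ a cocharacter of $A\cap G_{\rm der}$. Let $\Lambda^+$ be the set of $a\in\Lambda$ with $|\alpha(a)|\geq1$ for all simple roots $\alpha$. By the Cartan decomposition there is a compact set $\CC\subset G(F)^1$ with
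$$
G(F)^1=\CC\Lambda^+\CC.\leqno{(1)}
$$

Fix a closed embedding of $G$ in a general linear group, such that $A$ is diagonal. Let $\|g\|$ be the largest absolute value of an entry of $g$ or of $g^{-1}$. For an integer $m\geq1$, let $K_m$ be the group of $g\in G(F)$ congruent to $1$ modulo $\varpi^m$. For an integer $R\geq1$, put
$$
G[R]=\{g\in G(F)^1:\|g\|\leq q^R\}.
$$
Looking at matrix entries, we get
$$
gK_{m+2R}\,g^{-1}\subset K_m\quad(g\in G[R]),\qquad a^{-1}(K_m\cap P_0(F))\,a\subset K_m\quad(a\in\Lambda^+).\leqno{(2)}
$$
By (1), the set $G[R]$ is a union of at most $cR^{\dim A}$ double cosets of $K_1$. By (2), each of them has volume at most $q^{cR}$. Hence
$$
\vol\,G[R]\leq q^{cR}.\leqno{(3)}
$$

Given a compact set $\Omega'\subset\wt G(F)$, we define the \emph{truncated orbital integral}
$$
O_R(\gamma)=\vol\{g\in G[R]:g^{-1}\gamma g\in\Omega'\},\qquad\gamma\in\wt G(F).
$$
We estimate it on average in \ref{mean} and pointwise in \ref{pointwise}.

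\subsection{Sublevel sets}\label{sublevel}
The following lemma is of a standard type.

\begin{lem}
Let $P'$ be a compact open subgroup of $P_0(F)$, and let $\mathcal F$ be a compact subset of a finite-dimensional subspace of $F[P_0]$, with $0\notin\mathcal F$. There are $c,\kappa>0$ such that
$$
\vol\{x\in P':|\phi(x)|\leq\varepsilon\}\leq c\,\varepsilon^\kappa\qquad(\phi\in\mathcal F,\ \varepsilon>0).
$$
\end{lem}

\begin{proof}
By compactness it is enough to work near a point $(\phi_0,x_0)$ of $\mathcal F\times P'$. Choose a chart $\oo^d$ centred at $x_0$ on which all functions of the subspace are given by restricted power series. Since $P_0$ is smooth and connected, $\phi_0$ is not identically zero on the chart. After a linear change of coordinates, the series $\phi_0(t,0,\dots,0)$ is non-zero. Let $b$ be its Gauss norm and $k$ its Weierstrass degree.

For $\phi$ near $\phi_0$ and $t'\in\oo^{d-1}$ near $0$, the series $\phi(t,t')$ in $t$ has the same Gauss norm and the same Weierstrass degree. By Weierstrass preparation, $|\phi(t,t')|=b\prod_{i=1}^k|t-z_i|$ for $t\in\oo$, with $z_i\in\overline F$. If $k=0$ there is nothing to prove. Otherwise the set where this is at most $\varepsilon$ is covered by $k$ discs of radius $(\varepsilon/b)^{1/k}$. We conclude by integrating over $t'$.
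\end{proof}

\subsection{The mean estimate}\label{mean}

\begin{prop}
Let $\Omega,\Omega'\subset\wt G(F)$ be compact. There are $c,\kappa>0$ such that, for all $R\geq1$ and $\varepsilon>0$,
$$
\int_{\{\gamma\in\Omega:\,|D(\gamma)|\leq\varepsilon\}}O_R(\gamma)\,d\gamma\leq c\,R^{\dim A}\,\varepsilon^\kappa.
$$
\end{prop}

\begin{proof}
Enlarging $\Omega$ and $\Omega'$, we may assume that they are finite unions of cosets $\gamma K_1$. For $g\in G(F)^1$ put
$$
\Omega_g=\{\gamma\in\Omega:g^{-1}\gamma g\in\Omega'\},\qquad H_g=K_1\cap gK_1g^{-1}.
$$
The intersection of a coset of $K_1$ with a coset of $gK_1g^{-1}$ is empty or is one coset of $H_g$. So $\Omega_g$ is a union of at most $c$ cosets $\gamma H_g$.

Write $g=kak'$ with $k,k'\in\CC$ and $a\in\Lambda^+$. By \ref{norms}(2), there is a compact open subgroup $P'$ of $P_0(F)$, independent of $g$, such that $kP'k^{-1}\subset H_g$. Hence $\Omega_g$ is stable under right multiplication by $kP'k^{-1}$. Give $P'$ the Haar measure of mass $1$. Since $D(\gamma kxk^{-1})=D(k^{-1}\gamma k\,x)$, we obtain
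$$
\vol\{\gamma\in\Omega_g:|D(\gamma)|\leq\varepsilon\}
=\int_{\Omega_g}\vol\{x\in P':|D(k^{-1}\gamma k\,x)|\leq\varepsilon\}\,d\gamma.
$$
The elements $k^{-1}\gamma k$ stay in a fixed compact set. The right-translation coefficients of $D$ span a finite-dimensional space, so the functions $x\mapsto D(k^{-1}\gamma k\,x)$ stay in a fixed compact subset of a finite-dimensional subspace of $F[P_0]$. By part (iii) of the lemma of \ref{regular}, this subset can be chosen not to contain $0$. The lemma of \ref{sublevel} gives
$$
\vol\{\gamma\in\Omega_g:|D(\gamma)|\leq\varepsilon\}\leq c\,\varepsilon^\kappa\,\vol(H_g).
$$
The integral in the statement is the integral of the left side over $g\in G[R]$. The integral of $\vol(H_g)$ over one double coset of $K_1$ is $\vol(K_1)^2$, and there are at most $cR^{\dim A}$ such cosets.
\end{proof}

\subsection{Coordinates defined over an extension}\label{coordinates}

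\begin{lem}
Let $X$ be a smooth $F$-variety of pure dimension $d$, let $E/F$ be an extension of degree $e$, and let $\phi_1,\dots,\phi_d\in\mathcal O(X)\otimes_FE$. Suppose that, for all $F$-linear forms $\tau_1,\dots,\tau_d$ on $E$, each fibre of the map $(\tau_i\phi_i)_i:X\to\mathbb A^d$ contains at most $b$ points at which this map is \'etale. Then
$$
\int_{Y}|d\phi_1\wedge\dots\wedge d\phi_d|\leq b\,e^d,\qquad Y=\{x\in X(F):|\phi_i(x)|\leq1\text{ for all }i\}.
$$
\end{lem}

\begin{proof}
Choose a basis $(\epsilon_j)$ of $E$ over $F$ with $q^{-1}<|\epsilon_j|\leq1$ and $|\sum a_j\epsilon_j|=\max|a_j\epsilon_j|$ for all $a_j\in F$. Write $\phi_i=\sum_j\epsilon_j\phi_{ij}$ with $\phi_{ij}\in\mathcal O(X)$. On $Y$ the functions $\phi_{ij}$ take values in $\oo$. By multilinearity,
$$
|d\phi_1\wedge\dots\wedge d\phi_d|\leq\sum_{j_1,\dots,j_d}|d\phi_{1j_1}\wedge\dots\wedge d\phi_{dj_d}|.
$$
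By the change of variables formula, each of the $e^d$ terms has integral at most $b\,\vol(\oo^d)=b$ over $Y$.
\end{proof}

\subsection{Proof of Theorem 2}\label{prooftwo}
Fix a Chevalley model of $G$ over the integers of $F'$, adapted to $(B,T)$, and integral representatives $w$ for the elements of the Weyl group. In this subsection, \emph{bounded} means that all regular functions are bounded independently of $\gamma$, of $g$ and of the field $E$.

Since the statement is invariant under conjugation, we may assume $\gamma\in\Omega'$. Take $E$ as in \ref{regular}, with ring of integers $\oo_E$. By the Iwasawa decomposition, some element of $G(\oo_E)$ conjugates $\gamma$ into $\wt B(E)$. The conjugate is bounded, and so is its component $\gamma_1$ in $\wt T(E)$. By part (i) of the lemma of \ref{regular}, we have $\gamma_1=h^{-1}\gamma h$ for some $h\in G(E)$.

Let $g\in G(F)$ satisfy $g^{-1}\gamma g\in\Omega'$. The open subschemes $B\overline Uw$ cover the Chevalley model, and $\oo_E$ is local. So the Iwasawa decomposition gives, for some $w$,
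$$
h^{-1}g=t\,u\,\bar u\,w,\qquad t\in T(E),\ u\in U(E),\ \bar u\in\overline U(\oo_E).\leqno{(1)}
$$
It suffices to bound the volume of the set of classes of $g$ that belong to a given $w$. Put
$$
s=t^{-1}\gamma_1t=t^{-1}\theta(t)\gamma_1,\qquad u^{-1}su=sv.
$$
Then $sv=(\bar uw)\,g^{-1}\gamma g\,(\bar uw)^{-1}$ is bounded in $\wt B$. Hence $v$ and $t^{-1}\theta(t)$ are bounded. Let $(y_i)$ be a basis of the group of characters of $T/S_0$. Each $y_i$ has a power of the form $t\mapsto x(t^{-1}\theta(t))$, with $x$ a character of $T$. So the numbers $y_i(t)^{\pm1}$ are bounded.

Consider the functions $y_i(t)$, the root coordinates of $v$, and the root coordinates of $\bar u$, all defined by the decomposition (1). They are unchanged when $t$ is multiplied by an element of $S_0$. They are therefore regular functions $\phi_1,\dots,\phi_d$ on the open subset $S_\gamma\backslash hB\overline Uw$ of $(S_\gamma\backslash G)_E$, and $d=\dim S_\gamma\backslash G$. We have just seen that they are bounded on the set to be measured.

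In the coordinates $(t,u,\bar u)$, the form $\eta_G$ is a fixed multiple of $\eta_T\wedge du\wedge d\bar u$. By part (i) of the lemma of \ref{regular},
$$
|d\phi_1\wedge\dots\wedge d\phi_d|=c\,\Big|\prod_iy_i(t)\Big|\,|\det(1-\Ad_{\gamma_1}^{-1};\mathfrak u)|\,|\eta_G/\eta_{S_\gamma}|.
$$
As $\gamma_1$ is bounded, the two factors of $D(\gamma)$ in \ref{regular}(1) have the same absolute value up to bounded factors. So, on the set to be measured,
$$
|d\phi_1\wedge\dots\wedge d\phi_d|\geq c\,|D(\gamma)|^{1/2}\,|\eta_G/\eta_{S_\gamma}|.\leqno{(2)}
$$

Let $X$ be the intersection of the Galois conjugates of $S_\gamma\backslash hB\overline Uw$. It is defined over $F$ and contains all the $F$-rational points of that set. We apply the lemma of \ref{coordinates} to $X$ and to the $\phi_i$, rescaled by a fixed constant. It remains to see that $b$ can be chosen independently of $\gamma$.

Viewed on $G$, each $\phi_i$ is a quotient of two polynomials of bounded degree in the matrix entries: translation by $h$ and $w$ does not change degrees, and $\gamma_1$ only affects the coefficients. Since $[E:F]$ is bounded, the same holds for $\tau\phi_i$, which is a linear combination of the conjugates of $\phi_i$. An \'etale point of a fibre of $(\tau_i\phi_i)_i$ corresponds to an irreducible component of the fibre of the same map on an open subset of $G$. The number of these components is bounded, by B\'ezout's inequality \cite{He}. The lemma and (2) now give the theorem.\qed

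\subsection{The pointwise estimate}\label{pointwise}

\begin{cor}
For all regular $\gamma\in\wt G(F)$ and all $R\geq1$,
$$
O_R(\gamma)\leq c\,\nu(\gamma)\,R^{r(\gamma)}\,|D(\gamma)|^{-1/2}.
$$
\end{cor}

\begin{proof}
Fix $g\in G(F)$. If $s,s'\in S_\gamma(F)$ and both $sg$ and $s'g$ lie in $G[R]$, then $s's^{-1}\in G[2R]$. By Theorem 2 it is thus enough to show that $S_\gamma(F)\cap G[2R]$ meets at most $cR^{r(\gamma)}$ cosets of $S_\gamma(F)_0$. Such a coset is determined by the valuations of the eigenvalues. These valuations have bounded denominators and absolute value at most $2R$, and they form a vector in a fixed subspace of dimension $r(\gamma)$.
\end{proof}

\section{Reduction to the case of a compact element}

Let $\BB$ be the reduced Bruhat--Tits building of $G$ over $F$, with a metric invariant under the $F$-automorphisms of $G$. An element $\gamma\in\wt G(F)$ acts on $\BB$ through $\Int_\gamma$. We call $\gamma$ \emph{compact} if it fixes a point of $\BB$. In this section we assume that Theorem 1 holds at compact elements of all twisted spaces, and deduce that it holds at an arbitrary $\gamma_0\in\wt G(F)$. The argument is Casselman's \cite{Ca}; see \cite{Le2} for twisted characters on the regular set. We give it because we need it for distributions.

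\subsection{The parabolic subgroup attached to $\gamma_0$}\label{parabolic}
Some power of $\Int_{\gamma_0}$ acts on the adjoint group $G_{\rm AD}$ as conjugation by an element $x\in G_{\rm AD}(F)$. In characteristic $p$, a further power makes $x$ semisimple. In all cases the semisimple part of $x$ then lies in a maximal $F$-torus. After raising to a power once more, we can write
$$
x=\lambda(\varpi)\,y,
$$
where $\lambda$ is an $F$-rational cocharacter of $G_{\rm AD}$, and $y$ commutes with $\lambda$ and generates a relatively compact subgroup. The weight spaces of $\lambda$ on $\g_{\rm AD}$ are the sums of the generalized eigenspaces of $x$ with eigenvalues of a given valuation. So $\lambda$ is fixed by $\Int_{\gamma_0}$.

Let $P=MN$ be the parabolic subgroup defined by $\lambda$, so that $\lambda(\varpi)$ contracts $N$. Let $\overline N$ be the opposite radical. Then $\wt M=M\gamma_0$ is a twisted space under $M$. The element $\gamma_0$ is compact in $\wt M(F)$, because one of its powers acts on the reduced building of $M$ as $y$ does.

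The eigenvalues of $\Ad_{\gamma_0}$ have absolute value $<1$ on $\mathfrak n$ and $>1$ on $\bar{\mathfrak n}$. On $\mathfrak m$ they have absolute value $1$. Indeed, as in \ref{regular}, they consist of eigenvalues on root spaces of $M$, which can be read in $M_{\rm AD}$, and of the eigenvalues of an automorphism of a lattice.

\subsection{Small subgroups}\label{small}
Choose ultrametric norms on $\bar{\mathfrak n}(F)$, $\mathfrak m(F)$ and $\mathfrak n(F)$ with the following properties. The map $\Ad_{\gamma_0}$ is an isometry of $\mathfrak m(F)$ and does not increase the norm on $\mathfrak n(F)$, and its inverse does not increase the norm on $\bar{\mathfrak n}(F)$. Choose analytic charts at $1$, tangent to the identity, for $\overline N(F)$, $M(F)$ and $N(F)$. Their product is a chart for $G(F)$.

In this chart the group law is $X+Y+O(\|X\|\,\|Y\|)$. Hence the balls $J$ of sufficiently small radius are compact open subgroups, all normal in the largest one, which we call $J^0$. They have decompositions $J=J_{\overline N}J_MJ_N$, in either order. We take $J^0$ so small that $\omega$ is trivial on it, that the statement on eigenvalues in \ref{parabolic} holds for every $\mu\in\gamma_0J^0_M$, and that Theorem 1 for $\wt M$ holds on $\gamma_0J_M^0$.

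In each chart, $\Int_{\gamma_0}$ agrees with $\Ad_{\gamma_0}$ up to second order. Shrinking $J^0$ again, we get for all $J$ and all $\mu\in\gamma_0J_M^0$
$$
\Int_\mu(J_M)=J_M,\qquad\Int_\mu(J_N)\subset J_N,\qquad\Int_\mu^{-1}(J_{\overline N})\subset J_{\overline N}.\leqno{(1)}
$$
Since $\Int_\mu^k\in\Int(J_M^0)\,\Int_{\gamma_0}^k$, the groups $\Int_\mu^{-k}(J_N)$, for $k\geq0$, exhaust $N(F)$.

\subsection{Descent}\label{descent}
The character $\omega$ is trivial on $N(F)$. So the unnormalized Jacquet module $V_N$ is a representation $\tpi_N$ of $(\wt M(F),\omega)$, of finite length. Put
$$
t_J(\gamma)=\tr\big(\pi(e_J)\tpi(\gamma)\big),\qquad t^M_J(\mu)=\tr\big(\pi_N(e_{J_M})\tpi_N(\mu)\big).
$$

\begin{lem}
For $k\in J^0$ and $\mu\in\gamma_0J^0_M$, we have $t_J(k\mu k^{-1})=t_J^M(\mu)$.
\end{lem}

\begin{proof}
Since $J$ is normal in $J^0$, we may assume $k=1$. Let $\tau$ be the endomorphism $\pi(e_J)\tpi(\mu)$ of $V^J$. For $v\in V^J$, the vector $\tpi(\mu)v$ is fixed by $J_M$ and $J_{\overline N}$, by \ref{small}(1). So $\tau v=\pi(e_{J_N})\tpi(\mu)v$, and for $i\geq1$
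$$
\tau^iv=\pi(e_{J_N})\tpi(\mu)^iv=\tpi(\mu)^i\,\pi(e_{\Int_\mu^{-i}(J_N)})v.
$$
The projection $V^J\to V_N^{J_M}$ is surjective, by Jacquet's lemma. The formulas above show that it intertwines $\tau$ with $\tpi_N(\mu)$, and that $\tau$ is nilpotent on its kernel.
\end{proof}

The map $\Psi:J^0\times\gamma_0J_M^0\to\wt G(F)$, $\Psi(k,\mu)=k\mu k^{-1}$, is a submersion, because $1-\Ad_\mu$ is invertible on $\mathfrak n\oplus\bar{\mathfrak n}$. Its image $\Omega$ is a compact open neighbourhood of $\gamma_0$. The image of the product measure under $\Psi$ has a positive locally constant density on $\Omega$.

By Theorem 1 for $\wt M$, the function $t^M_J$ is the average of $\theta_{\tpi_N}$ over the cosets of $J_M$. As $J$ shrinks, it converges to $\theta_{\tpi_N}$ in $L^{1+\delta}(\gamma_0J_M^0)$, and it is eventually equal to it near each regular element. By the lemma, $t_J$ converges in $L^{1+\delta}(\Omega)$ to a function $\theta_{\tpi}$ with
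$$
\theta_{\tpi}(k\mu k^{-1})=\theta_{\tpi_N}(\mu).
$$
For $f\in C_c^\infty(\Omega)$ and small $J$ we have $\int f\,t_J\,d\gamma=\Theta_{\tpi}(f)$. This proves (i) and (ii) on $\Omega$.

The discriminants of $\mu$ in $\wt G$ and in $\wt M$ differ by the factor $\det(1-\Ad_\mu;\mathfrak n\oplus\bar{\mathfrak n})$, whose absolute value is bounded above and below. The torus $S_\mu$ is the same in $M$ and in $G$, and $M(F)^1\subset G(F)^1$. So local constancy and (iii) also pass from $\wt M$ to $\wt G$.

\section{The case of a compact element}

Let $\gamma_0\in\wt G(F)$ fix a point $o\in\BB$. Choose a congruence subgroup $K=K_{m_1}$ that fixes $o$ and on which $\omega$ is trivial, and put $\Omega=K\gamma_0K$. All elements of $\Omega$ fix $o$. We prove Theorem 1 on $\Omega$.

\subsection{Generators for the fixed vectors}\label{generators}
The space $V$ is generated under $G(F)^1$ by a finite-dimensional subspace. By \ref{norms}(1), we can therefore choose $J=K_{m_0}$, on which $\omega$ is trivial, such that
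$$
V=\sum_{k\in\CC,\ a\in\Lambda^+}\pi(ka)V^J.\leqno{(1)}
$$
The next lemma is Bernstein's argument for uniform admissibility; compare \cite{MS2}.

\begin{lem}
For all $m\geq1$ we have $V^{K_m}\subset\sum_{g\in G[cm]}\pi(g)V^J$.
\end{lem}

\begin{proof}
Choose $m'\leq m+c$ such that $kK_{m'}k^{-1}\subset K_m$ for all $k\in\CC$. For a simple root $\alpha$, let $LQ$ be the corresponding maximal parabolic subgroup containing $P_0$, with Levi factor $L\supset A$ and unipotent radical $Q$. Let $\overline Q$ be the opposite radical. Then $J=J_{\overline Q}J_LJ_Q$. Fix $b_\alpha\in\Lambda^+$, central in $L$, with $|\alpha(b_\alpha)|>1$.

Let $a\in\Lambda^+$ satisfy $|\alpha(a)|\geq q^{m'}|\alpha(b_\alpha)|$, and put $a'=ab_\alpha^{-1}\in\Lambda^+$. Then
$$
a'J_LJ_Qa'^{-1}\subset aJa^{-1},\qquad a'J_{\overline Q}\,a'^{-1}\subset K_{m'}.
$$
The first inclusion follows from \ref{norms}(2). The second holds because conjugation by $a'$ multiplies each entry of $\bar u-1$, for $\bar u\in\overline Q(F)$, by a number of absolute value at most $|\alpha(a')|^{-1}$. For $v\in\pi(a)V^J$ we deduce
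$$
\pi(e_{K_{m'}})v=\pi(e_{K_{m'}})\pi(e_{a'J_{\overline Q}a'^{-1}})v=\pi(e_{K_{m'}})\pi(e_{a'Ja'^{-1}})v\in\pi(e_{K_{m'}})\pi(a')V^J.
$$
We can repeat this until $|\alpha(a)|\leq q^{m+c}$ for all simple roots $\alpha$. Since $\pi(e_{K_m})\pi(k)=\pi(e_{K_m})\pi(k)\pi(e_{K_{m'}})$ for $k\in\CC$, the equality (1) shows that $V^{K_m}$ is spanned by the spaces $\pi(e_{K_m})\pi(ka)V^J$ with $ka\in G[cm]$. Finally $G[cm]$ is stable under left multiplication by $K_m$.
\end{proof}

\subsection{An effective submersion principle}\label{submersion}

\begin{lem}
Let $f:\oo^a\to\oo^b$ be given by restricted power series with coefficients in $\oo$. Suppose that at each point some $b\times b$ minor of the Jacobian matrix has absolute value at least $q^{-n}$. Then the image under $f$ of the Haar measure is invariant under translation by $\varpi^{2n+1}\oo^b$.
\end{lem}

\begin{proof}
Restrict $f$ to a coset of $\varpi^{n+1}\oo^a$. At one point of it, choose a square submatrix $\Phi$ of the Jacobian matrix with $|\det\Phi|\geq q^{-n}$. Then $\varpi^n\Phi^{-1}$ is integral. Fix the $a-b$ other variables. For $x,y$ in the resulting ball of dimension $b$,
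$$
|f(x)-f(y)-\Phi(x-y)|\leq q^{-n-1}|x-y|.
$$
So $\Phi^{-1}f$ is an isometry of this ball onto a ball of the same radius. The image of the measure under $f$ is then a Haar measure on a coset of $\varpi^{n+1}\Phi\,\oo^b$, a lattice that contains $\varpi^{2n+1}\oo^b$. It remains to integrate over the other variables.
\end{proof}

For $\gamma\in\Omega$ consider Harish-Chandra's operator
$$
T_\gamma=\int_K\tpi(x\gamma x^{-1})\,dx=\int_K\pi(x)\tpi(\gamma)\pi(x)^{-1}\,dx,
$$
where $K$ has measure $1$.

\begin{prop}
If $\gamma\in\Omega$ is regular and $m\geq c\,n(\gamma)+C$, then $T_\gamma V\subset V^{K_m}$.
\end{prop}

\begin{proof}
Put $P'=J\cap P_0(F)$, with measure $1$. By \ref{generators}(1) and \ref{norms}(2), the space $V$ is spanned by vectors $v$ that are fixed by $kP'k^{-1}$ for some $k\in\CC$. For such a vector,
$$
T_\gamma v=\int_{K\times P'}\tpi(f(x,z))v\,dx\,dz,\qquad f(x,z)=x\gamma x^{-1}\,kzk^{-1}.
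$$
It suffices to show that the image under $f$ of $dx\,dz$ is invariant under left translation by $K_m$.

Up to isomorphisms that are bounded and have bounded inverses, the differential of $f$ at $(x,z)$ is the map
$$
\g\oplus\mathfrak p_0\to\g,\qquad(X,Y)\mapsto(\Ad_{\gamma'}^{-1}-1)X+\Ad_kY,\qquad\gamma'=x\gamma x^{-1}.
$$
Its maximal minors are regular functions of $(\gamma',k)\in\wt G\times G$. By part (ii) of the lemma of \ref{regular}, they have no common zero at which $D(\gamma')\neq0$. By the Nullstellensatz, some power $D(\gamma')^j$ lies in the ideal that they generate. As $(\gamma',k)$ stays in a compact set, at every point one of the minors has absolute value at least $c|D(\gamma)|^j$.

Now $f$ is analytic in $(\gamma,k,x,z)$. We can cover $\Omega\times\CC\times K\times P'$ by finitely many product charts, independent of $\gamma$, in which $f$ is given by integral restricted power series and the invariant measures are constant multiples of the additive ones. In each of them the lemma applies with $n\leq j\,n(\gamma)+C$. In each of the finitely many target charts, left translation by an element of $K_m$ moves points by at most $Cq^{-m}$. So the image measure is invariant under $K_m$ for $m\geq2j\,n(\gamma)+C$.
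\end{proof}

\subsection{Convex subcomplexes}\label{convex}
The group $G(F)^1$ acts properly on $\BB$, with finitely many orbits of facets. Let $\sigma_1,\dots,\sigma_l$ represent these orbits. By \ref{norms}(1), the functions $\log\|g\|$ and $d(o,go)$ on $G(F)^1$ are each bounded by an affine function of the other.

For an integer $R\geq1$, let $\Sigma_R$ be the smallest convex subcomplex of $\BB$ that contains the closed ball of centre $o$ and radius $R$. It is stable under every element of $G(F)$ or $\wt G(F)$ that fixes $o$.

\begin{lem}
The complex $\Sigma_R$ is contained in the ball of centre $o$ and radius $cR$. In particular it is finite.
\end{lem}

\begin{proof}
Every facet that meets the ball of radius $R$ has the form $g\sigma_i$ with $g\in G[cR]$. By \ref{norms}(2), there is $m\leq cR$ such that $K_m$ fixes all these facets pointwise. Then $K_m$ fixes a chamber, so it preserves types. Its fixed set is therefore a convex subcomplex, and it contains $\Sigma_R$.

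We bound this fixed set. A point of it can be written $kax$, with $k\in\CC$, $a\in\Lambda^+$ and $x$ in a fixed bounded set. Then $a^{-1}K_{m+c}\,a$ lies in a fixed compact set. Let $\alpha$ be a simple root, and fix $u_0\neq1$ in the intersection of $K_1$ with the root group of $-\alpha$. With $b_\alpha$ as in \ref{generators}, choose a power $a_1$ of $b_\alpha$ such that $a_1u_0a_1^{-1}\in K_{m+c}$ and $|\alpha(a_1)|\leq cq^m$. The matrix $u_0-1$ has a non-zero entry whose weight is a negative multiple of $\alpha$. Since $a^{-1}a_1u_0a_1^{-1}a$ is bounded, we get $|\alpha(a)|\leq c|\alpha(a_1)|\leq cq^m$. Hence $d(o,kax)\leq cm$.
\end{proof}

\subsection{Truncated characters}\label{truncated}
For each integer $e\geq0$, Schneider and Stuhler \cite[I.2]{SS} attach to each facet $\sigma$ a compact open subgroup $\UU_\sigma=U_\sigma^{(e)}$ of $G(F)$. These groups shrink to $\{1\}$ as $e$ grows. The construction is canonical, so $\Int_\gamma(\UU_\sigma)=\UU_{\gamma\sigma}$ for $\gamma\in\wt G(F)$. We take $e$ so large that $\omega$ is trivial on all the $\UU_\sigma$ and that $V$ is the sum of the spaces $V^{\UU_x}$, for $x$ a vertex. Then $\tpi(\gamma)$ maps $V^{\UU_\sigma}$ onto $V^{\UU_{\gamma\sigma}}$.

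We use the following theorem, which holds over every non-archimedean local field. It is due to Meyer and Solleveld \cite[Theorem 2.4]{MS1}, and to Schneider and Stuhler \cite[II.3]{SS} when $\Sigma=\BB$.
\begin{enumerate}
\item[(1)] \emph{For a non-empty convex subcomplex $\Sigma$ of $\BB$, the complex of oriented chains of $\Sigma$ with coefficients $\sigma\mapsto V^{\UU_\sigma}$ is a resolution of $\sum_xV^{\UU_x}$, where $x$ runs over the vertices of $\Sigma$.}
\end{enumerate}

Let $V_R$ be this sum for $\Sigma=\Sigma_R$. It is finite-dimensional, and stable under $\pi(K)$ and $\tpi(\Omega)$. The spaces $V_R$ increase and exhaust $V$. Put
$$
\chi_R(\gamma)=\tr(\tpi(\gamma);V_R),\qquad\gamma\in\Omega.
$$
This function is locally constant. By (1),
$$
\chi_R(\gamma)=\sum_{\sigma\subset\Sigma_R,\ \gamma\sigma=\sigma}(-1)^{\dim\sigma}\,\epsilon_\sigma(\gamma)\,\tr(\tpi(\gamma);V^{\UU_\sigma}),\leqno{(2)}
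$$
where $\epsilon_\sigma(\gamma)=\pm1$ is the effect of $\gamma$ on the orientation of $\sigma$.

Let $\Omega'$ be the set of elements of $\Omega\,G(F)^1$ that stabilize one of the facets $\sigma_i$. It is compact, because $G(F)^1$ acts properly, and it does not depend on $\tpi$. We use it to define $O_R$.

\begin{lem}
For all $\gamma\in\Omega$ and $R\geq1$ we have $|\chi_R(\gamma)|\leq C\,O_{cR}(\gamma)$.
\end{lem}

\begin{proof}
Let $\sigma=g\sigma_i$, with $g\in G(F)^1$, be a facet of $\Sigma_R$ stable under $\gamma$. Then $g^{-1}\gamma g\in\Omega'$, and $g\in G[cR]$ by \ref{convex}. Since $|\omega(g)|=1$,
$$
|\tr(\tpi(\gamma);V^{\UU_\sigma})|=|\tr(\tpi(g^{-1}\gamma g);V^{\UU_{\sigma_i}})|\leq C.
$$
For a given $i$, the elements $g$ that give $\sigma$ form a coset of the stabilizer of $\sigma_i$ in $G(F)^1$, whose volume is a fixed positive number. So (2) has at most $c\,O_{cR}(\gamma)$ terms.
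\end{proof}

\subsection{End of the proof of Theorem 1}\label{end}
The space $V^J$ is finite-dimensional, so it lies in $V_C$. By the lemma of \ref{generators}, we get $V^{K_m}\subset V_R$ for $R\geq cm+C$. By the proposition of \ref{submersion}, for regular $\gamma\in\Omega$ we thus have
$$
T_\gamma V\subset V_R\quad\text{as soon as}\quad R\geq c\,n(\gamma)+C.\leqno{(1)}
$$
Since $V_R$ is stable under $\pi(K)$, we have $\chi_R(\gamma)=\tr(T_\gamma;V_R)$. So $\chi_R(\gamma)$ does not depend on $R$ in the range (1). Call this value $\theta_{\tpi}(\gamma)$. It is a locally constant function of the regular element $\gamma$. Taking the smallest $R$ in the range (1), and combining the lemma of \ref{truncated} with the corollary of \ref{pointwise}, we obtain assertion (iii).

By (1), the function $\chi_{R+1}-\chi_R$ is supported in the set where $|D(\gamma)|\leq Cq^{-R/c}$. The lemma of \ref{truncated}, the proposition of \ref{mean} and \ref{norms}(3) give
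$$
\|\chi_{R+1}-\chi_R\|_1\leq C\,R^{\dim A}\,q^{-c_1R},\qquad\|\chi_{R+1}-\chi_R\|_\infty\leq C\,q^{c_2R},
$$
where $c_1,c_2>0$ do not depend on $\tpi$. For $0\leq\delta<c_1/c_2$, the inequality $\|\phi\|_{1+\delta}^{1+\delta}\leq\|\phi\|_1\|\phi\|_\infty^\delta$ shows that $\sum_R\|\chi_{R+1}-\chi_R\|_{1+\delta}$ is finite. Hence $\chi_R$ converges to $\theta_{\tpi}$ in $L^{1+\delta}(\Omega)$. This proves (ii).

Finally let $f\in C_c^\infty(\Omega)$. The operator $\tpi(f)$ has finite rank, so its image lies in $V_R$ for large $R$. For such $R$,
$$
\Theta_{\tpi}(f)=\tr(\tpi(f);V_R)=\int_\Omega f(\gamma)\chi_R(\gamma)\,d\gamma.
$$
Letting $R$ tend to infinity, we obtain (i). Together with Section 4, this proves Theorem 1.\qed

\section{Consequences}

By Theorem 1, a linear combination of twisted characters that vanishes on the regular set is zero. So an identity between twisted characters can be checked on regular elements, in every characteristic. In the rest of this section we take $\wt G=G$ and $\omega=1$. The deductions follow those known in characteristic zero, where Theorem 1 was available.

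\subsection{Density of regular orbital integrals}\label{density}
We use the spectral density theorem, which is valid in every characteristic \cite{Fl}: if $f\in C_c^\infty(G(F))$ and $\Theta_\pi(f)=0$ for all irreducible $\pi$, then every invariant distribution vanishes on $f$.

\begin{cor}
If all regular semisimple orbital integrals of $f\in C_c^\infty(G(F))$ vanish, then every invariant distribution on $G(F)$ vanishes on $f$.
\end{cor}

\begin{proof}
By Theorem 1 we have $\Theta_\pi(f)=\int f\theta_\pi$, and the integral converges absolutely. Apply Weyl's integration formula, in which the sum runs over the countably many conjugacy classes of maximal tori. Every term vanishes, so $\Theta_\pi(f)=0$.
\end{proof}

\subsection{Orthogonality relations}\label{orthogonality}
In characteristic zero, the following formula was conjectured by Kazhdan and proved in \cite{SS} and \cite{Be}.

\begin{cor}
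Suppose that the centre of $G(F)$ is compact. For representations $\pi$ and $\pi'$ of finite length,
$$
\sum_i(-1)^i\dim\mathrm{Ext}^i_{G(F)}(\pi,\pi')=\sum_S\frac{1}{|W_S|}\int_{S(F)}|D(s)|\,\theta_\pi(s^{-1})\,\theta_{\pi'}(s)\,ds.
$$
Here $S$ runs over the conjugacy classes of elliptic maximal tori, $W_S$ is the quotient by $S(F)$ of its normalizer in $G(F)$, and $S(F)$ has measure $1$. The right side converges absolutely.
\end{cor}

\begin{proof}
Let $G_i$ be the stabilizer of $\sigma_i$ in $G(F)$, and define the Euler--Poincar\'e function
$$
f(g)=\sum_i\frac{(-1)^{\dim\sigma_i}}{\vol(G_i)}\,\mathbf 1_{G_i}(g)\,\epsilon_{\sigma_i}(g)\,\tr(\pi(g^{-1});V^{\UU_{\sigma_i}}).
$$
For $\Sigma=\BB$, the complex \ref{truncated}(1) is a projective resolution of $\pi$. So the left side of the formula is $\Theta_{\pi'}(f)$, for every $\pi'$.

Let $P=MN$ be a proper parabolic subgroup and $\tau$ an irreducible representation of $M(F)$. For a generic unramified twist of $\tau$, the central characters in the Jacquet module of $\pi$ differ from that of $\tau$. All the groups $\mathrm{Ext}^i$ from $\pi$ to the induced representation then vanish. By continuity, $f$ has trace zero on every representation induced from $P$. So the constant term of $f$ along $P$ has trace zero on every $\tau$. By spectral density for $M$, the non-elliptic regular orbital integrals of $f$ vanish.

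Let $s$ be regular and elliptic. It fixes a point of $\BB$, and by Theorem 2 it stabilizes only finitely many facets. The integral $\int_{G(F)}f(g^{-1}sg)\,dg$ is the sum \ref{truncated}(2) for $s^{-1}$, taken over all these facets. It therefore equals $\theta_\pi(s^{-1})$. We conclude by applying Weyl's formula to the absolutely convergent integral $\Theta_{\pi'}(f)=\int f\theta_{\pi'}$.
\end{proof}

\subsection{Multiplicities of $K$-types}\label{types}
In characteristic zero, integrability exponents and their consequences for multiplicities are studied by Glazer, Gordon and Hendel \cite{GGH}.

\begin{cor}
Let $K$ be a compact open subgroup of $G(F)$. There is $\epsilon>0$ with the following property. For every $\pi$ of finite length there is $C$ such that every irreducible representation $\tau$ of $K$ occurs in $\pi$ with multiplicity at most $C(\dim\tau)^{1-\epsilon}$.
\end{cor}

\begin{proof}
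Take $\delta\leq1$ as in Theorem 1(ii) for $\Omega=K$, and put $t=1+1/\delta\geq2$. Give $K$ measure $1$. The multiplicity is $\int_K\theta_\pi\,\overline{\tr\,\tau}$, which is at most $\|\theta_\pi\|_{1+\delta}\|\tr\,\tau\|_t$. Since $\|\tr\,\tau\|_2=1$ and $|\tr\,\tau|\leq\dim\tau$, we have $\|\tr\,\tau\|_t\leq(\dim\tau)^{1-2/t}$.
\end{proof}

\end{document}
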